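\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Area}{\operatorname{Area}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Index one minimal surface of genus three in $(M^3,g)$ with $Ric_g>0$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a metric of positive sectional curvature on $S^3/Q_8$ which contains a closed embedded orientable minimal surface of genus three and Morse index one. This disproves the conjecture of Schoen that such surfaces have genus at most two when the Ricci curvature is positive. In particular, the genus bound of Ros is sharp in positive curvature. The surface is the largest slice of a sweepout whose maximal area cannot be lowered by small perturbations.
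\end{abstract}

\section{Introduction}

One parameter min-max theory produces minimal surfaces of Morse index one. In three-manifolds of positive Ricci curvature, such surfaces were obtained by Marques and Neves \cite{MN}. Zhou \cite{Z} then showed that, under the same curvature condition and in dimensions three to seven, every closed orientable embedded minimal hypersurface is the largest slice of some sweepout. He deduced that the Almgren--Pitts hypersurface has least area, and that it has index one if it is orientable. Ketover, Marques and Neves \cite{KMN} excluded the non-orientable alternative. In dimension three they also realized the Heegaard genus by a minimal surface of index one.

This leads to the question of how large the genus of an index one surface can be. Ros \cite{R} proved that it is at most three when $Ric_g\ge0$. The bound is attained in a flat torus by the P surface of Schwarz, as was shown by Ross \cite{Rs}. For $Ric_g>0$, Schoen conjectured that the genus is at most two (see \cite{N}\cite{V}). Together with min-max theory, this would bound the Heegaard genus of these manifolds by two without using Ricci flow. Viana \cite{V} confirmed the conjecture for spherical space forms with large fundamental group.

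In this paper we show that the conjecture is false, even for positive sectional curvature. Unless a boundary is mentioned, minimal surfaces are \emph{connected, closed, embedded and orientable}. Let $Q_8=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ act on the unit quaternions $S^3$ by left multiplication.

\begin{theorem}\label{main}
There is a smooth metric $g$ of positive sectional curvature on $M=S^3/Q_8$, and a minimal surface $\Si\subset(M,g)$ of genus three, such that $\Si$ has Morse index one and nullity zero.
\end{theorem}

\begin{remark}
The universal cover of $(M,g)$ is a strictly convex hypersurface of $\R^4$. Since $\Si$ is nondegenerate, the conclusion holds for an open set of metrics. Our metric is not round, and we do not decide the conjecture for metrics of constant curvature.
\end{remark}

The question about the genus now has a complete answer.

\begin{corollary}\label{genera}
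The genera of index one minimal surfaces in closed orientable three-manifolds of positive Ricci curvature are exactly $0,1,2,3$.
\end{corollary}

Using the sweepouts of \cite{Z}, we also show that the example is a mountain pass in the fundamental class.

\begin{theorem}\label{pass}
With $(M,g)$ and $\Si$ as above, there is a sweepout $\{\Si_t\}_{t\in[-1,1]}$ of $M$ such that:
\begin{itemize}
\item[$(i)$] $\Si_0=\Si$, and $\Area(\Si_t)<\Area(\Si)$ for $t\ne0$;
\item[$(ii)$] $\max_t\Area(\psi_t(\Si_t))\ge\Area(\Si)$ for every continuous family of diffeomorphisms $\psi_t$ which are sufficiently $C^1$-close to the identity.
\end{itemize}
\end{theorem}

\begin{remark}
We do not know whether $\Si$ has least area among the minimal surfaces of $(M,g)$.
\end{remark}

Let us describe the proof. The boundary of the four-dimensional cube consists of eight flat cubes, and $Q_8$ permutes them simply transitively. We put one cell of the P surface in each cube, following the reflection pattern used by Karcher, Pinkall and Sterling \cite{KPS} in the round sphere. The quotient surface has genus three and avoids the edges, where all the curvature is located. It differs from the P surface in the torus only in that opposite necks are joined with a quarter turn. We have to show that this twist destroys the three translational Jacobi fields and creates no new negative direction.

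Our test for index one resembles the argument in \cite[\S7]{Z}. There one fixes the direction of a good sweepout, and studies the variations orthogonal to it for the second variation form. We apply our test separately to the eight hexagons which make up the surface. A hexagon is swept by its translates, and orthogonality to a translation is a condition on integrals along the edges. This reduces the problem to a quadratic form in two variables. Its coefficients come from two explicit Jacobi fields, which we build from quadratic differentials as in Montiel--Ros \cite{MR} and Ejiri--Kotani \cite{EK}. The splitting of functions by reflections is taken from Ross \cite{Rs}, and replacing boundary conditions by finitely many integral conditions is Weinstein's classical method for lower eigenvalue bounds.

Section \ref{hex} recalls the Schwarz hexagon. In Section \ref{fields} we construct the two Jacobi fields, and in Section \ref{ineq} we use them to bound the second variation on the hexagon. Section \ref{surface} builds the surface of genus three and computes its index. The main results are proved in Section \ref{proofs}. Three elementary estimates for integrals are left to the Appendix.

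\section{The Schwarz hexagon}\label{hex}

Let $F$ be the cell of the P surface in the cube $C=[-1,1]^3$, and let $H=F\cap[0,1]^3$. We use the following classical facts (see \cite{S}\cite{Rs}).
\begin{itemize}
\item[(P1)] $F$ is a properly embedded minimal surface in $C$, diffeomorphic to a sphere with six holes, and invariant under all symmetries of $C$. It avoids the edges of $C$ and meets each face orthogonally along one closed curve. It continues smoothly by reflection in the faces.
\item[(P2)] $H$ is a disk bounded by the arcs $a_i=H\cap\{x_i=0\}$ and $b_i=H\cap\{x_i=1\}$, in the cyclic order $a_1,b_2,a_3,b_1,a_2,b_3$. It is invariant under $\iota(x)=(1,1,1)-x$.
\item[(P3)] For one choice of the unit normal, $N=(N_1,N_2,N_3)$ is a double cover of the spherical octant $\{N_1,N_2,N_3\ge0\}$, with deck transformation $\iota$. It is branched only at the center $o$ of $H$, and $N(o)=(1,1,1)/\sqrt3$. Both $a_i$ and $b_i$ are mapped bijectively onto the side $\{N_i=0\}$.
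\end{itemize}
The coordinate permutations and $\iota$ generate the dihedral group of the hexagon, of order $12$. We write $\sigma$ for the exchange of $x_1$ and $x_2$.

The second variation form is
$$Q(u,v)=\int_H\langle\nabla u,\nabla v\rangle-|A|^2uv,\qquad u,v\in W^{1,2}(H),$$
and $Q(u)=Q(u,u)$. No boundary condition is imposed. \emph{We always compute in the pull-back of the round metric by $N$.} It is conformal to the induced metric, and the potential $|A|^2$ becomes the constant $2$. The edges become geodesics of length $\pi/2$ meeting at right angles.

A \emph{Jacobi field} is a solution of $\Delta w+2w=0$, and its \emph{flux} is the outward conormal derivative $\partial_\eta w$. For an edge $e$ put $m_e(u)=\int_eu\,ds$. If a Jacobi field $w$ has constant flux $j_e$ on each edge $e$, then
\begin{equation}\label{green}
Q(u,w)=\sum_ej_e\,m_e(u).
\end{equation}
For example, $N_i$ has flux $-1$ on $a_i$ and $b_i$, and flux $0$ on the other edges. Also $m_e(N_i)=0$ for $e=a_i,b_i$, and $m_e(N_i)=1$ otherwise. The function
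$$n=N_1+N_2+N_3>0$$
is the normal velocity of the translates of $H$ along the diagonal, and $Q(n)=-12$.

\begin{lemma}\label{positive}
Let $D\subset H$ be a connected Lipschitz domain, and $w$ a Jacobi field which is smooth and positive on $\overline D$. Suppose that $u\not\equiv0$ vanishes on a nonempty union of boundary arcs, and that $w$ has zero flux on the rest of $\partial D$. Then $\int_D|\nabla u|^2-2u^2>0$.
\end{lemma}
\begin{proof}
After integration by parts, the integral equals $\int_Dw^2|\nabla(u/w)|^2$.
\end{proof}

\section{Jacobi fields from quadratic differentials}\label{fields}

Let $d=H\cap\{x_1=x_2\}$ and $H^+=H\cap\{x_2\ge x_1\}$. The boundary of $H^+$ consists of $d$, a half $b_3^+$ of $b_3$, the edges $a_1$ and $b_2$, and a half $a_3^+$ of $a_3$. Denote the vertices by $v_1=b_3\cap a_1$, $v_2=a_1\cap b_2$ and $v_3=b_2\cap a_3$.

Since $\iota$ exchanges the two halves of $H$, the map $N$ identifies the interior of $H^+$ with the octant slit from $(1,1,0)/\sqrt2$ to $N(o)$. Introduce $\zeta=t+i\varphi$ by
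$$N=\big(\sech t\cos(\varphi+\tfrac\pi4),\ \sech t\sin(\varphi+\tfrac\pi4),\ \tanh t\big).$$
Then $H^+$ is the half strip $\{t>0,\ |\varphi|<\pi/4\}$ slit along $\{\varphi=0,\ t\le t_0\}$, where $\cosh4t_0=7$. The metric is $\sech^2t\,|d\zeta|^2$. The function
$$z=\sqrt{(7-\cosh4\zeta)/8}$$
maps $H^+$ conformally onto the lower half plane, with $z(o)=0$. With $k=\sqrt3/2$, the boundary correspondence is
$$d\to[-k,k],\quad b_3^+\to[k,1],\quad a_1\to[1,\infty],\quad b_2\to[-\infty,-1],\quad a_3^+\to[-1,-k].$$

We parametrize $a_1$ and $b_2$ by the latitude $\theta\in[0,\pi/2]$, so that $\sin\theta=\tanh t$ and $\theta=\pi/2$ at $v_2$. Put
$$\rho(\theta)=\sqrt{1-\tfrac14\sin^22\theta},\qquad \xi(\theta)=\cos^2\theta/\rho(\theta).$$
Then $z=1/\xi$ on $a_1$, $z=-1/\xi$ on $b_2$, and $z=\rho(\frac\pi4-\varphi)$ on $b_3^+$. The function $\xi$ decreases from $1$ to $0$, and
\begin{equation}\label{xi}
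1-\xi^2=\frac{\sin^2\theta}{\rho^2},\qquad 1-k^2\xi^2=\frac{(1+\sin^2\theta)^2}{4\rho^2},\qquad
dt=\frac{-d\xi}{2\xi\sqrt{(1-\xi^2)(1-k^2\xi^2)}}.
\end{equation}

\subsection{General construction}

We will use the two functions
$$q_1=\frac{\sqrt{z^2-k^2}}{z^3},\qquad
q_2=\frac{(1+z)(1+cz)+pz^2}{z^3}\sqrt{\frac{z-k}{z+1}},\qquad c=\frac{1-k}{2k}.$$
The roots are positive for $z>k$, and the real constant $p$ is chosen below. Both functions are imaginary on $d$ and real on $b_3^+\cup a_1\cup b_2$. On $a_3^+$, $q_1$ is real and $q_2$ is imaginary. Near $z=0$ both have the form
\begin{equation}\label{nores}
q=z^{-3}\big(\mathrm{const}+O(z^2)\big).
\end{equation}
For $q_2$ this is the reason for the value of $c$.

\begin{lemma}\label{weier}
For $q=q_1$ or $q_2$ there is a Jacobi field $w\in W^{1,2}(H^+)$ with
\begin{equation}\label{hess}
\nabla^2w+w\,g_{S^2}=\re(q\,d\zeta^2),\qquad w|_d=0.
\end{equation}
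It is unique up to adding multiples of $N_2-N_1$, and has the following properties.
\begin{itemize}
\item[$(a)$] $w$ is continuous on $H^+$. It is $C^1$ up to the boundary, except at $o$ and, for $q=q_2$, at $v_3$.
\item[$(b)$] On an edge where $q$ is real, the flux is constant, and the derivatives along the edge satisfy $w''+w=f$. Here $f=q/\cos^2\theta$ on $a_1,b_2$, and $f=-q$ on $b_3^+,a_3^+$. On an edge where $q$ is imaginary, $w''+w=0$.
\item[$(c)$] The flux on $b_3^+$ is zero.
\end{itemize}
\end{lemma}
\begin{proof}
The vector function
$$\Phi=\cosh^2t\,(\partial_tN+i\partial_\varphi N)=\big(-\sinh(\zeta+\tfrac{i\pi}4),\ i\cosh(\zeta+\tfrac{i\pi}4),\ 1\big)$$
is holomorphic. Put $X=\re\int\Phi q\,d\zeta$ and $w=\langle X,N\rangle$. As $dX$ is tangent to the sphere, $X=\nabla w+wN$. Differentiating gives the equation in \eqref{hess}, whose trace is $\Delta w+2w=0$. Its solutions differ by linear functions of $N$.

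Near $o$, $\zeta-t_0$ is a holomorphic function of $z^2$ with a simple zero. By \eqref{nores},
$$\Phi q\,d\zeta=\big(\mathrm{const}\cdot\Phi(t_0)z^{-2}+O(1)\big)dz.$$
So $X$ is the real part of a meromorphic function of $z$ with a simple pole. Since $\langle\Phi(t_0),N\rangle$ vanishes to second order in $z$, the function $w$ is Lipschitz in $z$.

Along $d\setminus\{o\}$, $dX$ is parallel to $\nu=(-1,1,0)$, because $q$ is imaginary there. The other components of $X$ are therefore locally constant on $d\setminus\{o\}$. They have the same values on both sides of $o$, since $zX$ is real analytic for small real $z$. After a translation we have $X(d\setminus\{o\})\subset\R\nu$, which means $w|_d=0$. The remaining translations add multiples of $N_2-N_1$.

The norm $|q|\cosh^2t$ of $dX$ is bounded away from $o$ and, for $q=q_2$, away from $v_3$. There $\zeta=\zeta_3=-i\pi/4$ and $\Phi(\zeta_3)=(0,i,1)$. Moreover $q_2=-R/(\zeta-\zeta_3)+O(1)$ for a real constant $R$. Hence
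\begin{equation}\label{log}
X=\big(0,\ R\arg(\zeta-\zeta_3),\ -R\log|\zeta-\zeta_3|\big)+\text{a Lipschitz function}.
\end{equation}
As $N(v_3)=(1,0,0)$, $w$ is continuous at $v_3$ and its gradient grows at most logarithmically. This proves $(a)$ and $w\in W^{1,2}$.

The edges are geodesics, so $(b)$ consists of the tangential and mixed components of \eqref{hess}. At a right-angled corner where $w$ is $C^1$, the flux on one edge equals the derivative of $w$ along the other edge towards the corner. Applying this at $d\cap b_3^+$ gives $(c)$.
\end{proof}

Points have zero capacity, so the singular points in $(a)$ do not affect Green's formula.

\subsection{The first field}

\begin{proposition}\label{first}
There is a Jacobi field $w_1\in W^{1,2}(H)$, odd under both $\sigma$ and $\iota$, and nonnegative on $H^+$, such that:
\begin{itemize}
\item[$(a)$] its flux is a constant $j_1>0$ on $a_1\cup b_2$, and zero on $a_3\cup b_3$;
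\item[$(b)$] $m_{a_1}(w_1)=m_{b_2}(w_1)=m_1$, where $0<m_1<9j_1$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $q=q_1$. The reflection $\iota\sigma$ of $H^+$ is $\varphi\mapsto-\varphi$. It sends $z$ to $-\bar z$ and preserves $\re(q_1d\zeta^2)$. By averaging, we may take $w$ invariant under $\iota\sigma$. Then $w$ has zero flux on $b_3^+\cup a_3^+$, and the same constant flux $j_1$ on $a_1$ and $b_2$. By Lemma \ref{weier} and \eqref{xi},
\begin{align*}
w''+w&=-\frac{\sin2\varphi}{2\rho(\frac\pi4-\varphi)^3},& w(0)&=0,& w'(\tfrac\pi4)&=j_1&&\text{on }b_3^+,\\
w''+w&=\frac{1-\sin^4\theta}{2\rho^3},& w'(0)&=0,& w'(\tfrac\pi2)&=j_1&&\text{on }a_1.
\end{align*}
Note that $\rho(\frac\pi2-\theta)=\rho(\theta)$, and put
\begin{equation}\label{I}
I=\int_0^{\pi/4}\frac{\cos2\theta\,(\cos\theta-\sin\theta)}{\rho^3}\,d\theta=\int_0^{\pi/2}\frac{\cos2\theta\cos\theta}{\rho^3}\,d\theta.
\end{equation}
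Multiplying the first equation by $\sin\varphi$ and integrating gives $w(v_1)-j_1=I/2$. Multiplying the second by $\sin\theta$, integrating, and replacing $\theta$ by $\frac\pi2-\theta$ gives
$$w(v_1)+j_1=\int_0^{\pi/2}\frac{(1-\cos^4\theta)\cos\theta}{2\rho^3}\,d\theta=\frac{1-I}2.$$
Here we used $1-\cos^4\theta=(1-\sin^4\theta)-\cos2\theta$ and $(\sin\theta/\rho)'=(1-\sin^4\theta)\cos\theta/\rho^3$. Integrating the second equation once more, without a weight, we arrive at
$$w(v_1)=\frac14,\qquad j_1=\frac14-\frac I2,\qquad m_1+j_1=\int_0^{\pi/2}\frac{1-\sin^4\theta}{2\rho^3}\,d\theta.$$
The following is proved in the Appendix.

\begin{claim}\label{c1}
$j_1>0.0627$ and $m_1+j_1<0.625$.
\end{claim}

It follows that $m_1<9j_1$. On $b_3^+$ we have $w''+w\le0$ with endpoint values $0$ and $\frac14$, so $w\ge0$ there. On $a_1$ we have $w''+w\ge0$ with $w(0)=\frac14$ and $w'(0)=0$, so $w\ge\frac14\cos\theta$. Thus $m_1>0$, and $w\ge0$ on $\partial H^+$. Lemma \ref{positive}, applied to the negative part of $w$ with the Jacobi field $n$, gives $w\ge0$ on $H^+$. Let $w_1$ be the $\sigma$-odd extension of $w$ to $H$. It is invariant under $\iota\sigma$, hence odd under $\iota$.
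\end{proof}

\subsection{The second field}

\begin{proposition}\label{second}
There is a Jacobi field $w_2\in W^{1,2}(H^+)$ such that:
\begin{itemize}
\item[$(a)$] $w_2=0$ on $d\cup a_3^+$;
\item[$(b)$] its flux is zero on $b_3^+\cup a_1$, and a constant $j_2>0$ on $b_2$;
\item[$(c)$] $j_2>0.36\,m_2$, where $m_2=m_{b_2}(w_2)$.
\end{itemize}
\end{proposition}
\begin{proof}
Take $q=q_2$. The flux of $N_2-N_1$ on $a_1$ is $1$, so we can normalize $w$ to have zero flux on $a_1$. Put
$$h(\xi)=\sqrt{(1+\xi)(1+k\xi)},\qquad G(\theta)=\big[(1-\xi)(\xi-c)-p\big]h(\xi),$$
and \emph{define $p$ by the condition $\int_0^{\pi/2}G\,d\theta=0$}. We need two more estimates from the Appendix.

\begin{claim}\label{c2}
$0.082<p<0.084$.
\end{claim}
\begin{claim}\label{c3}
$\int_0^{\pi/2}G(\theta)\tan(\theta/2)\,d\theta<0.55\,p$.
\end{claim}

On $a_1$ we have $w'(0)=0$. Multiplying $w''+w=q_2/\cos^2\theta$ by $\cos\theta$ and using \eqref{xi}, we get
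$$w(v_2)=\int_{a_1}q_2\,dt=\frac12\int_0^1\frac{\xi+c+p/(1+\xi)}{\sqrt{(1-\xi)(1+k\xi)}}\,d\xi.$$
The derivative of $\sqrt{(1-\xi)(1+k\xi)}$ is $-k(\xi+c)/\sqrt{(1-\xi)(1+k\xi)}$. Also
$$\int_0^1\frac{d\xi}{(1+\xi)\sqrt{1-\xi}}=\sqrt2\log(1+\sqrt2)<1.25.$$
Hence
\begin{equation}\label{wv2}
w(v_2)<\tfrac1{\sqrt3}+0.63\,p.
\end{equation}

On $b_2$, \eqref{xi} gives $w''+w=G/\sin\theta$. We have $w'(\frac\pi2)=0$ because the flux on $a_1$ vanishes. So
\begin{equation}\label{onb2}
w(\theta)=w(v_2)\sin\theta+\int_\theta^{\pi/2}\frac{G(s)}{\sin s}\sin(s-\theta)\,ds.
\end{equation}
In particular $w(v_3)=\int_0^{\pi/2}G=0$. Thus $w$ vanishes at both ends of $a_3^+$, an arc of length $\pi/4$ on which $w''+w=0$. This proves $(a)$.

To find the flux on $b_2$, use \eqref{log}, where $R=-G(0)=p\,h(1)$. On $a_3^+$ we have $w\equiv0$, so $X=\nabla w$ is parallel to $(0,0,1)$, and $X_2=0$. Near $v_3$, $\arg(\zeta-\zeta_3)$ equals $\pi/2$ on $a_3^+$ and $0$ on $b_2$. Hence $X_2=-\pi R/2$ on $b_2$. The outward conormal there is $(0,-1,0)$, so
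$$j_2=\tfrac\pi2\sqrt{2+\sqrt3}\;p>3.03\,p.$$
Finally, integrate \eqref{onb2}. By \eqref{wv2} and Claim \ref{c3},
$$m_2=w(v_2)+\int_0^{\pi/2}G\tan(\theta/2)\,d\theta<0.578+1.18\,p.$$
As $p>0.082$, we have $3.03\,p>0.36\,(0.578+1.18\,p)$, which gives $(c)$.
\end{proof}

\section{Second variation on the hexagon}\label{ineq}

The next lemma is essentially contained in the theorem of Ross \cite{Rs}. We include a proof because we need strict inequalities.

\begin{lemma}\label{ross}
Let $u\in W^{1,2}(H)$ be nonzero. Then $Q(u)>0$ in each of the following cases:
\begin{itemize}
\item[$(a)$] $u$ is odd under $\sigma$;
\item[$(b)$] $u$ is odd under $\iota$;
\item[$(c)$] $u$ has mean zero for the spherical area form.
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ Let $\phi\ge0$ be the first eigenfunction of $Q$ on $H^+$, with Dirichlet condition on $d$ and Neumann condition elsewhere. Let $\mu$ be its eigenvalue. Pairing with $w_1$ gives
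$$\mu\int_{H^+}\phi w_1=j_1\big(m_{a_1}(\phi)+m_{b_2}(\phi)\big)>0.$$
Since $w_1\ge0$, we get $\mu>0$.

$(b)$ Suppose that $\phi$ is a nonzero $\iota$-odd Neumann eigenfunction with eigenvalue $\le0$. By $(a)$, its odd part under any transposition of coordinates vanishes. So $\phi$ is invariant under permutations, and it is odd under the three reflections conjugate to $\iota\sigma$. Their fixed sets are the diagonals joining opposite vertices, which cut $H$ into six congruent triangles. On the triangle containing $a_1$, the Jacobi field $N_2+N_3$ is positive and has zero flux on $a_1$. Lemma \ref{positive} gives $Q(\phi)>0$, a contradiction.

$(c)$ The $\iota$-even part of $u$ is a function of mean zero on the octant. The first nonzero Neumann eigenvalue of the octant is $6>2$. The odd part is covered by $(b)$.
\end{proof}

We can now state the orthogonality test.

\begin{lemma}\label{test}
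Suppose that $w\ne0$, $Q(w)\le0$ and $Q(u,w)=0$. Then either $u\in\R w$ or $Q(u)>0$. In particular, if $u\ne0$ and $m_e(u)=0$ for all six edges, then $Q(u)>0$.
\end{lemma}
\begin{proof}
Otherwise $Q\le0$ on the two-dimensional span of $u$ and $w$. This span contains a nonzero function of mean zero, contradicting Lemma \ref{ross}$(c)$. For the last statement take $w=n$ and use \eqref{green}.
\end{proof}

\begin{proposition}\label{two}
Let $u\in W^{1,2}(H)$ and $\alpha=m_{b_2}(u)$.
\begin{itemize}
\item[$(a)$] If $u$ is even under $\sigma$ and $m_{a_1}(u)=m_{b_3}(u)=0$, then $Q(u)\ge-\frac{22}{31}\alpha^2$.
\item[$(b)$] If $u$ is odd under $\sigma$ and vanishes on $a_3$, then $Q(u)\ge\frac{18}{25}\alpha^2$.
\end{itemize}
In both cases, if $\alpha=0$ and $u\ne0$, then $Q(u)>0$.
\end{proposition}
\begin{proof}
$(a)$ Put $\beta=m_{a_3}(u)$, and write $u=u_++u_-$ with $u_\pm\circ\iota=\pm u_\pm$. Then $Q(u)=Q(u_+)+Q(u_-)$. On $b_1,b_2,a_3$, the edge integrals of both $u_+$ and $u_-$ are $\frac\alpha2,\frac\alpha2,\frac\beta2$.

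The function
$$\ell=\tfrac\beta4(N_1+N_2)+\big(\tfrac\alpha2-\tfrac\beta4\big)N_3$$
has the same six edge integrals as $u_+$. By \eqref{green}, $Q(u_+-\ell,\ell)=0$. By Lemma \ref{test}, $Q(u_+-\ell)\ge0$. Hence
$$Q(u_+)\ge Q(\ell)=\tfrac14\beta^2-\alpha\beta.$$

For $u_-$, use symmetries of $H$ to move the pair $(a_1,b_2)$ to $(b_2,a_3)$ and to $(a_3,b_1)$. Let $w$ be the sum of the two resulting copies of $w_1$. It is odd under $\iota$. On $b_1,b_2,a_3$ its fluxes are $j_1,j_1,2j_1$, and its edge integrals are $m_1,m_1,2m_1$. So
$$Q(w)=12j_1m_1,\qquad Q(u_-,w)=2j_1(\alpha+\beta).$$
By Lemma \ref{ross}$(b)$, the Cauchy--Schwarz inequality holds for $Q$ on $\iota$-odd functions. Together with Proposition \ref{first}$(b)$ it gives
$$Q(u_-)\ge\frac{j_1}{3m_1}(\alpha+\beta)^2\ge\frac1{27}(\alpha+\beta)^2.$$
Adding the two bounds,
$$Q(u)\ge\frac{31}{108}\Big(\beta-\frac{50}{31}\alpha\Big)^2-\frac{22}{31}\alpha^2.$$
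If $\alpha=0$ and $Q(u)\le0$, then $\beta=0$, and $u=0$ by Lemma \ref{test}.

$(b)$ Extend $w_2$ to a $\sigma$-odd function on $H$. Both $u$ and $w_2$ vanish on $d\cup a_3$, so Green's formula gives $Q(u,w_2)=2j_2\alpha$ and $Q(w_2)=2j_2m_2$. By Lemma \ref{ross}$(a)$, $m_2>0$ and the Cauchy--Schwarz inequality applies. Thus $Q(u)\ge2(j_2/m_2)\alpha^2\ge0.72\,\alpha^2$. The last statement is Lemma \ref{ross}$(a)$.
\end{proof}

The proof of Theorem \ref{main} rests on the inequality $\frac{18}{25}>\frac{22}{31}$.

\section{The surface of genus three}\label{surface}

\subsection{Construction}

Identify $\R^4$ with the quaternions, with coordinates $x_0,x_1,x_2,x_3$. The group $Q_8$ acts by signed permutations of the coordinates. It acts freely away from the origin, and it permutes the eight vectors $\pm e_i$ simply transitively.

Fix a small $\delta>0$. Let $\chi\ge0$ be a smooth, even, convex function which vanishes exactly on $[-1,1]$ and has $\chi(1+\delta)=1$. For small $\epsilon\ge0$ put
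$$Y_\epsilon=\Big\{x\in\R^4:\ \sum_{i=0}^3\chi(x_i)+\epsilon|x|^2=1\Big\}.$$
These are smooth $Q_8$-invariant convex hypersurfaces. Radial projection identifies $Y_\epsilon/Q_8$ with $M=S^3/Q_8$. The induced metrics $g_\epsilon$ on $M$ depend smoothly on $\epsilon$. For $\epsilon>0$ the defining function has positive definite Hessian, so $g_\epsilon$ has positive sectional curvature by the Gauss equation.

\begin{proposition}\label{construct}
For small $\delta$, the manifold $(M,g_0)$ contains a minimal surface $\Si^0$ of genus three, and $g_0$ is flat near $\Si^0$. Up to scaling, $\Si^0$ is isometric to $F$ with the identifications
\begin{equation}\label{glue}
(1,x_2,x_3)\sim(-1,x_3,-x_2)
\end{equation}
and those obtained from \eqref{glue} by cyclic permutation of the coordinates. Its second fundamental form is that of $F$.
\end{proposition}
\begin{proof}
Let $U\subset Y_0$ be the open set where at least two coordinates lie in $(-1,1)$. Locally it is the product of a plane curve and $\R^2$, so it is flat. It is made of eight flat cubes of side $2$, joined across their faces by slabs of a common thickness $l\le2\delta$.

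Cut every slab in the middle. This divides $U$ into eight cells, according to which $\pm x_i$ is largest. With $r=1+l/2$, each cell is isometric to
$$\{x\in rC:\ \text{at least two coordinates lie in }(-1,1)\}.$$
Since $F$ avoids the edges of $C$, this set contains $rF$ when $\delta$ is small.

Place a copy of $rF$ in each cell. This involves no choice, because $F$ has all the symmetries of the cube. Copies in adjacent cells are mirror images of each other. By (P1), their union is a smooth embedded two-sided minimal surface in $Y_0$, invariant under signed permutations. Let $\Si^0$ be its quotient by $Q_8$. It is embedded and two-sided, hence orientable.

The cell in which $x_0$ is largest is a fundamental domain. Left multiplication by $-\mathbf i$ is
$$(x_0,x_1,x_2,x_3)\mapsto(x_1,-x_0,x_3,-x_2).$$
It maps the face $x_1=x_0$ of this cell to the face $x_1=-x_0$, and gives \eqref{glue}. The elements $-\mathbf j$ and $-\mathbf k$ give the cyclic permutations of \eqref{glue}. Gluing boundary circles does not change the Euler characteristic, which is $2-6=-4$. So $\Si^0$ has genus three.
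\end{proof}

\subsection{Index and nullity}

\begin{proposition}\label{index}
The surface $\Si^0$ has index one and nullity zero.
\end{proposition}
\begin{proof}
The ambient metric is flat near $\Si^0$, so the second variation is
$$Q_F(u)=\int_F|\nabla u|^2-|A|^2u^2,$$
where $u\in W^{1,2}(F)$ has traces which agree under the identifications. We have $Q_F(1)<0$. It therefore suffices to prove that $Q_F(u)>0$ for all such $u\ne0$ with $\int_F|A|^2u=0$.

\medskip\noindent\textbf{Part 1: splitting by reflections.}
Write $u=\sum_\varepsilon u_\varepsilon$, where $\varepsilon\in\{+,-\}^3$ and $u_\varepsilon$ has parity $\varepsilon_i$ in $x_i$. Restrict these functions to $H$. Then
$$Q_F(u)=8\sum_\varepsilon Q(u_\varepsilon),\qquad u_\varepsilon=0\text{ on }a_i\text{ if }\varepsilon_i=-.$$

Let $m_\varepsilon=m_{b_1}(u_\varepsilon)$. Integrate the identity $u(1,x_2,x_3)=u(-1,x_3,-x_2)$ over the boundary circle against $1$, $\operatorname{sgn}x_2$, $\operatorname{sgn}x_3$ and $\operatorname{sgn}(x_2x_3)$. For all signs $s,s'$ this gives
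$$m_{(+,s,s')}+m_{(-,s,s')}=s\big(m_{(+,s',s)}-m_{(-,s',s)}\big).$$
Solving these four equations,
\begin{equation}\label{rel}
m_{-++}=m_{+--}=0,\qquad m_{-+-}=m_{+-+},\qquad m_{--+}=-m_{++-}.
\end{equation}
The cyclic permutations of \eqref{rel} hold on $b_2$ and $b_3$.

\medskip\noindent\textbf{Part 2: the components $u_{+++}$ and $u_{---}$.}
The first has spherical mean zero on $H$. By Lemma \ref{ross}$(c)$, $Q(u_{+++})>0$ unless $u_{+++}=0$.

For the second, consider $w=\sum_i(1-x_i)N_i$. It is the Jacobi field generated by dilations centered at $(1,1,1)$. It is positive on $H$, since $N_i>0$ forces $x_i<1$. It has zero flux on each $b_i$, since the center lies in the mirror $\{x_i=1\}$. As $u_{---}$ vanishes on $a_1\cup a_2\cup a_3$, Lemma \ref{positive} gives $Q(u_{---})>0$ unless $u_{---}=0$.

\medskip\noindent\textbf{Part 3: the other six components.}
They form three pairs $(u_\varepsilon,u_{-\varepsilon})$ which are permuted cyclically. So it is enough to treat $u'=u_{++-}$ and $u''=u_{--+}$. We have $u'=0$ on $a_3$, and $u''=0$ on $a_1\cup a_2$. By \eqref{rel} and its cyclic permutations,
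$$m_{b_3}(u')=m_{b_3}(u'')=0,\qquad m_{b_2}(u'')=m_{b_2}(u'),\qquad m_{b_1}(u'')=-m_{b_1}(u').$$
Split $u'=u'_{\rm ev}+u'_{\rm od}$ and $u''=u''_{\rm ev}+u''_{\rm od}$ into even and odd parts under $\sigma$. The vanishing conditions pass to each part. Since $\sigma$ exchanges $b_1$ and $b_2$, the last two relations become
\begin{equation}\label{couple}
m_{b_2}(u''_{\rm ev})=m_{b_2}(u'_{\rm od})=:\alpha,\qquad m_{b_2}(u''_{\rm od})=m_{b_2}(u'_{\rm ev}).
\end{equation}
Proposition \ref{two} applies to $u''_{\rm ev}$ and $u'_{\rm od}$, and gives
$$Q(u''_{\rm ev})+Q(u'_{\rm od})\ge\Big(\frac{18}{25}-\frac{22}{31}\Big)\alpha^2=\frac8{775}\,\alpha^2.$$
By the last statement of that proposition, the left side is positive unless both functions vanish.

Next, $Q(N_3)=0$, and $Q(u'_{\rm ev},N_3)=-m_{a_3}(u'_{\rm ev})-m_{b_3}(u'_{\rm ev})=0$. By Lemma \ref{test}, $Q(u'_{\rm ev})\ge0$, with equality only if $u'_{\rm ev}$ is a multiple of $N_3$. By Lemma \ref{ross}$(a)$, $Q(u''_{\rm od})\ge0$, with equality only if $u''_{\rm od}=0$. Suppose that both equalities hold. Then \eqref{couple} gives $m_{b_2}(u'_{\rm ev})=0$. As $m_{b_2}(N_3)=1$, this forces $u'_{\rm ev}=0$.

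Hence $Q(u')+Q(u'')>0$ unless $u'=u''=0$. Together with Part 2, this proves $Q_F(u)>0$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{index}, the Jacobi operator of $\Si^0\subset(M,g_0)$ is invertible. The metrics $g_\epsilon$ converge smoothly to $g_0$. By the implicit function theorem (see \cite{W}), for small $\epsilon>0$ there are $g_\epsilon$-minimal normal graphs $\Si^\epsilon$ over $\Si^0$ which converge smoothly to $\Si^0$. They are embedded and orientable, and have genus three.

The eigenvalues of their Jacobi operators converge to those of $\Si^0$. So for small $\epsilon$ the first eigenvalue is negative and the second is positive. Take $g=g_\epsilon$ and $\Si=\Si^\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genera}]
The upper bound is due to Ros \cite{R}. Genus zero and genus one are realized by the equator of $S^3$ and the Clifford torus of $\R\mathbb P^3$. The round $S^3/Q_8$ has Heegaard genus two, so it contains an index one surface of genus two by \cite{KMN}. Genus three is given by Theorem \ref{main}.
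\end{proof}

\begin{proof}[Proof of Theorem \ref{pass}]
Since $Ric_g>0$, \cite[Proposition 3.6]{Z} provides a sweepout satisfying $(i)$. For small $|t|$, its slices are the normal graphs over $\Si$ of a smooth family of functions which have the sign of $t$.

Let $\phi>0$ be the first eigenfunction of the Jacobi operator of $\Si$, and $Q_\Si$ the second variation form. The second eigenvalue is positive, so there is $\lambda>0$ with $Q_\Si(f)\ge\lambda\|f\|^2_{W^{1,2}}$ whenever $\int_\Si f\phi=0$. The graph of $f$ has area
$$\Area(\Si)+\tfrac12Q_\Si(f)+O\big(\|f\|_{C^1}\|f\|^2_{W^{1,2}}\big).$$
Hence there is $r>0$ such that this area is at least $\Area(\Si)$ if $\int_\Si f\phi=0$ and $\|f\|_{C^1}<r$.

Choose $t_1>0$ so that the slices with $|t|\le t_1$ are graphs of $C^1$ norm less than $r/2$. Let $\psi_t$ be close enough to the identity. Then $\psi_t(\Si_t)$, for $|t|\le t_1$, is the graph of a function $f_t$ depending continuously on $t$, with $\|f_t\|_{C^1}<r$ and $f_{-t_1}<0<f_{t_1}$. So $\int_\Si f_t\phi=0$ for some $t$, and this slice proves $(ii)$.
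\end{proof}

\section{Appendix}

All integrals in $\theta$ are over $[0,\pi/2]$ unless limits are shown. We use the complete elliptic integrals of modulus $\frac12$,
$$K=\int\rho^{-1}d\theta=1.685750\ldots,\qquad E=\int\rho\,d\theta=1.467462\ldots,$$
and the standard identities $\int\rho^{-2}d\theta=\pi/\sqrt3$ and $\int\rho^{-3}d\theta=\frac43E$. We also use the symmetry $\theta\mapsto\frac\pi2-\theta$ together with
$$\cos^4\theta+\sin^4\theta=2\rho^2-1,\qquad \cos^6\theta+\sin^6\theta=3\rho^2-2.$$

\begin{proof}[Proof of Claim \ref{c1}]
By symmetry,
$$m_1+j_1=\frac14\int\frac{3-2\rho^2}{\rho^3}\,d\theta=E-\frac K2<0.625.$$
The function $v\mapsto(1-v/4)^{-3/2}$ is convex on $[0,1]$, and $(4/3)^{3/2}<1.54$. Hence $\rho^{-3}\le1+0.54\sin^22\theta$. The numerator in the first integral of \eqref{I} is nonnegative, so we may insert this bound there. Unfolding to $[0,\pi/2]$ and putting $s=\sin\theta$,
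$$I\le\int_0^1(1-2s^2)\big(1+0.54\cdot4s^2(1-s^2)\big)ds=\frac13+0.54\cdot\frac8{105}<0.3745.$$
Thus $j_1=\frac14-\frac I2>0.0627$.
\end{proof}

\begin{proof}[Proof of Claim \ref{c2}]
The first moments of $\xi$ are
\begin{gather*}
\int\xi\,d\theta=\frac K2\approx0.84288,\qquad
\int\xi^2d\theta=\frac\pi2-\frac\pi{2\sqrt3}\approx0.66390,\\
\int\xi^3d\theta=\frac32K-\frac43E\approx0.57201,
\end{gather*}
with errors below $10^{-5}$. Put $\kappa=(1+k)/2=0.933012\ldots$, and recall that $c=0.077350\ldots$. From $h^2=(1+\kappa\xi)^2-(1-\kappa)^2\xi^2$ we get
$$0\le1+\kappa\xi-h\le\tfrac12(1-\kappa)^2<0.0023.$$
Expand
$$(1-\xi)(\xi-c)(1+\kappa\xi)=-\kappa\xi^3+\big((1+c)\kappa-1\big)\xi^2+(1+c-c\kappa)\xi-c.$$
The moments give, with errors below $10^{-4}$,
$$\int(1-\xi)(\xi-c)(1+\kappa\xi)\,d\theta\approx0.19549,\qquad \int(1+\kappa\xi)\,d\theta\approx2.35721.$$
Let $J(s)=\int[(1-\xi)(\xi-c)-s]\,h\,d\theta$. This function is strictly decreasing, and $J(p)=0$. For $s\in[0.082,0.084]$ the bracket has absolute value at most $0.17$. So replacing $h$ by $1+\kappa\xi$ changes $J(s)$ by at most $0.17\cdot0.0023\cdot\frac\pi2<0.0007$. Therefore
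$$|J(s)-(0.19549-2.35721\,s)|<0.001.$$
The linear expression exceeds $0.002$ at $s=0.082$, and is less than $-0.002$ at $s=0.084$. The claim follows.
\end{proof}

\begin{proof}[Proof of Claim \ref{c3}]
The concave quadratic $(1-\xi)(\xi-c)$ vanishes at $\theta=0$. It exceeds $0.12$ at $\theta=\pi/6$, where $\xi=3/\sqrt{13}$. It is less than $0.07$ at $\theta=3\pi/8$, where $\xi=0.1565\ldots$. By Claim \ref{c2}, there are
$$0<\theta_1<\pi/6<\theta_2<3\pi/8$$
such that $G>0$ exactly on $(\theta_1,\theta_2)$. Put $\tau=\tan(\theta_2/2)<0.67$. Since $\int G=0$,
$$\int G\tan(\theta/2)\,d\theta=\int G\,\big(\tan(\theta/2)-\tau\big)\,d\theta.$$
The last integrand is nonpositive on $[\theta_1,\pi/2]$. On $[0,\theta_1]$ we have $0\le-G\le p\,h(1)$ and $0\le\tau-\tan(\theta/2)\le0.67-\theta/2$. Hence the integral is at most
$$p\sqrt{2+\sqrt3}\int_0^{\pi/6}\Big(0.67-\frac\theta2\Big)d\theta<1.932\cdot0.283\,p<0.55\,p.\qedhere$$
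\end{proof}

\end{document}
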